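\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage[boxed]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exact and Nearly Exact Equilibria of Constant Cost\\ in Undirected Multicast Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a multicast game, $n$ agents select paths to a common root in an undirected network, and the users of each edge pay equal parts of its cost. The central question about these games, going back to Anshelevich et al.\ (FOCS 2004), is whether a stable network can be built for a constant times the optimal cost. This is known for broadcast games and for quasi-bipartite graphs. On general graphs, the best published bound on the price of stability is $O(\log\log n)$. In this paper, we show that for every graph and every $\eps\in(0,1]$, there is a routing tree of cost $O(\log(2/\eps))$ times the optimum in which no agent can save more than an $\eps$ fraction of the cost of \emph{the edges that she uses alone}. In particular, every multicast game has a $(1+\eps)$-approximate equilibrium of constant cost ratio, and the \emph{exact} price of stability is at most $42$ on all graphs when every terminal hosts at least two agents. The tree is a local minimum of a bounded potential. This potential does not track individual deviations, but we recover the agents' true costs by averaging over group deviations of heavy-tailed size. The same method shows that multicast games with arbitrary agent weights always have $5/2$-approximate pure equilibria.
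\end{abstract}

\section{Introduction}

A network design game is played on a graph with edge costs. Each of $n$ agents selects a path between her source and her sink, and each selected edge is paid for in equal parts by its users. A state is a Nash equilibrium if no agent can pay less by changing her own path, and its social cost is the total cost of the selected edges. The worst equilibrium can cost $\Omega(n)$ times the optimum, even on two parallel edges. Research has therefore concentrated on the best equilibrium, which is the network a designer would propose to agents who are free to leave it. The ratio of its cost to the optimum is the \emph{price of stability} (PoS).

Anshelevich \emph{et al.}~\cite{ADKTWR} proved that the PoS is at most $H_n=1+1/2+\dots+1/n$, showed that this is tight in directed graphs, and asked what happens in undirected graphs. Most later work concerns \emph{multicast games}, where all agents have the same sink, called the root. The source vertices are called \emph{terminals}. For \emph{broadcast games}, where every vertex other than the root is a terminal, a sequence of papers~\cite{FKLOS,LL,BFM} ended with the constant bound of Bil\`o, Flammini and Moscardelli. Freeman, Haney and Panigrahi~\cite{FHP} extended that bound to quasi-bipartite graphs, in which no two nonterminals are adjacent. For general graphs, Li's bound of $O(\log n/\log\log n)$~\cite{Li} was recently improved to $O(\log\log n)$ by Mamageishvili~\cite{Mam}.

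In this paper, we obtain bounds that are independent of $n$ and make no assumption on the graph. Let $T^*$ be an optimal tree.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$, every undirected multicast game has a routing tree $T$ with
\[
c(T)\le \bigl(42+7\ln(1/\eps)\bigr)\,c(T^*)
\]
that has both of the following properties.
\begin{enumerate}
\item[(a)] By changing her path, an agent can save at most $\eps$ times the total cost of the edges of $T$ of which she is the only user. In particular, $T$ is a $(1+\eps)$-approximate Nash equilibrium.
\item[(b)] If the cost of every edge outside $T$ is multiplied by $1+\eps$, then $T$ is an exact Nash equilibrium.
\end{enumerate}
\end{theorem}

By part (a), every agent plays an exact best response unless she is alone at a leaf of $T$. Taking $\eps=1$ gives a bound on the price of stability itself.

\begin{theorem}\label{thm:exact}
If every terminal hosts at least two agents, then the price of stability of an undirected multicast game is at most $42$.
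\end{theorem}

Part (b) says that every multicast game is within an arbitrarily small relative perturbation of a game with constant PoS. Equivalently, a small subsidy turns $T$ into an exact equilibrium. Our proof is constructive.

\begin{theorem}\label{thm:alg}
Let $\eps\in(0,1]$ be rational. A tree of cost $O(\log(2/\eps))\,c(T^*)$ with properties (a) and (b) can be found in time polynomial in the input size, $1/\eps$ and $c(T^*)/\min_e c(e)$. In time polynomial in the input size and $1/\eps$ alone, one can find a tree of cost $O(\log(2/\eps))\,c(T^*)$, together with edge subsidies of total value at most $\eps\, c(T^*)$ that make it an exact Nash equilibrium.
\end{theorem}

The method has two further consequences. The first concerns weighted agents, who share each edge in proportion to their weights. Here pure equilibria need not exist, and the known existence guarantee has an approximation factor that is logarithmic in the ratio of the weights~\cite{CR}.

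\begin{theorem}\label{thm:weighted}
Every undirected multicast game with weighted agents has a $5/2$-approximate pure Nash equilibrium. If the smallest weight is $1$ and the total weight is $W$, there is one of cost $O(\log 2W)\,c(T^*)$.
\end{theorem}

The second determines how much stability is possible when the cost must be almost optimal.

\begin{theorem}\label{thm:nearopt}
For every $\delta\in(0,1]$, every undirected multicast game has an $O(\log(2/\delta))$-approximate Nash equilibrium of cost at most $(1+\delta)\,c(T^*)$. The dependence on $\delta$ is optimal, even for broadcast games.
\end{theorem}

Table~\ref{tab} compares these results with earlier ones. When some agents are alone at their terminals, we do not improve the $O(\log\log n)$ bound for exact equilibria of the unperturbed game. In particular, Theorem~\ref{thm:exact} is incomparable with the results of~\cite{BFM,FHP}. We also do not prove that the dependence on $\eps$ in Theorem~\ref{thm:main} is optimal.

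\begin{table}[ht]
\centering
\caption{Stability and cost in undirected single sink games.}\label{tab}
\begin{tabular}{|l|c|c|c|}
\hline
Games & Approximation factor & Cost ratio & Source\\
\hline
Broadcast & exact & $O(1)$ & \cite{BFM}\\
Quasi-bipartite multicast & exact & $O(1)$ & \cite{FHP}\\
Multicast & exact & $O(\log\log n)$ & \cite{Mam}\\
Multicast, $\ge2$ agents per terminal & exact & $42$ & \textbf{Theorem~\ref{thm:exact}}\\
\hline
Multicast & $H_n$ & $1$ & \cite{AL}\\
Multicast & $1+\eps$ & $O(\log(2/\eps))$ & \textbf{Theorem~\ref{thm:main}}\\
Multicast & $O(\log(2/\delta))$ & $1+\delta$ & \textbf{Theorem~\ref{thm:nearopt}}\\
\hline
Weighted multicast & $O(\log 2w_{\max})$ & $O(\log 2W/\log 2w_{\max})$ & \cite{CR}\\
Weighted multicast & $5/2$ & $O(\log 2W)$ & \textbf{Theorem~\ref{thm:weighted}}\\
\hline
\end{tabular}
\end{table}

We now describe how the analysis differs from earlier work. The bounds for general multicast games~\cite{ADKTWR,Li,Mam} use Rosenthal's potential $\sum_e c(e)H_{n_e}$~\cite{Ros}, where $n_e$ is the number of users of $e$. When one agent moves, the potential changes exactly as her cost does, so its minimizers are equilibria. But $H_m$ is unbounded, and the minimizers can cost $\Omega(\sqrt{\log\log n})$ times the optimum even in broadcast games~\cite{KM}.

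The constant bounds of~\cite{BFM,FHP} keep Rosenthal's potential and control the order of moves. Whenever a new edge is bought, nearby agents are made to use it, and its cost is charged to a nearby part of $T^*$. This requires the vertices of the current tree to stay close to the terminals, which is the reason for the restrictions on the graph.

We change the potential instead. We look for a function $f$ such that $\sum_e c(e)f(n_e)$ has two properties.
\begin{enumerate}
\item It is within a constant factor of the social cost. That is, $f$ is bounded.
\item Its minimizers are exact or nearly exact equilibria.
\end{enumerate}
These appear to conflict. If $f$ is bounded, its increments cannot stay within any constant factor of the true cost shares $1/m$. Our $f$ has increments of order $m^{-1-\theta}$ for a small constant $\theta$, so it almost ignores what an individual pays on a heavily used edge.

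The conflict is resolved by the fact that a minimizer also resists deviations by groups. In an undirected graph, a detour of one agent closes a cycle, and any amount $t$ of traffic can be pushed around that cycle. Each $t$ gives one inequality. We average these inequalities with weights of order $t^{\theta-2}$. On an edge of load $m$, the large values of $t$ amplify the increment by a factor $m^{\theta}$, which cancels the damping. For a suitable choice of weights, the average is \emph{exactly} $1/(m+1)$ on an edge that the agent joins. On an edge that she leaves, it is $-1/m$ plus a summable error. A second, symmetric average then moves all of this error onto the edges of load one. This averaging argument is our main technical contribution.

\subsection{Related Work}

The best published lower bounds on the PoS are $1.818$ for broadcast games and $1.862$ for multicast games~\cite{BCFM}. For undirected games with arbitrary source-sink pairs, the PoS is $O((\log\log n)^2)$~\cite{Mam}.

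Several relaxations of equilibrium have been studied. Albers and Lenzner~\cite{AL} show that an optimal multicast tree is an $H_n$-approximate equilibrium, and that this is tight. Lee and Ligett~\cite{LL} consider deviators who must pay the whole cost of their new path. Augustine \emph{et al.}~\cite{ACFK} show that subsidies of about $37\%$ of the optimum suffice, and may be needed, to stabilize a minimum spanning tree in a broadcast game. They ask how good a network can be stabilized with a given budget, and Theorem~\ref{thm:alg} shows that any fixed fraction of the optimum secures a constant factor. In directed graphs, approximation helps very little: dividing the costs of the private edges in the example of~\cite{ADKTWR} by $\alpha$ forces a cost ratio of about $H_n/\alpha$ on every $\alpha$-approximate equilibrium.

For weighted agents, Chen and Roughgarden~\cite{CR} show that pure equilibria may fail to exist, and prove the tradeoff in Table~\ref{tab} for general networks. Albers~\cite{Alb} gives a lower bound of $\Omega(\log W/\log\log W)$ on the PoS of weighted undirected games. Modified potentials are a standard tool for approximate equilibria~\cite{CR,GP}, but in those works the increments of the potential approximate the cost shares.

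We use several ideas from earlier papers. Averaging over groups of different sizes that move along a path appears in the homogenization step of~\cite{BFM,FHP}, for Rosenthal's potential. Our cost analysis adapts the group rerouting argument of Mamageishvili~\cite{Mam}, using a redistribution of demand on a tree as in Gupta \emph{et al.}~\cite{GKPR}. In Theorem~\ref{thm:main}, this argument serves only to improve the cost ratio from $O(1/\eps)$ to $O(\log(2/\eps))$. Flows with concave costs, and the fact that trees are optimal for them, are classical~\cite{Gil,Zan}. Our main averaging weights form the Sibuya distribution~\cite{Sib}.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be a connected undirected graph, possibly with parallel edges, with root $r$. Edge costs are positive, and we scale them so that $\min_e c(e)=1$. Each of the $n\ge1$ agents is located at a terminal other than $r$, and several agents may share a terminal. A \emph{state} assigns to each agent $i$ a simple path $P_i$ from her terminal to $r$. The \emph{load} $n_e$ is the number of these paths that contain $e$, and agent $i$ pays $\sum_{e\in P_i}c(e)/n_e$. The state is an \emph{$\alpha$-approximate Nash equilibrium} if no agent pays more than $\alpha$ times what she would pay after changing her own path.

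A \emph{routing tree} is a state whose paths form a tree, and we identify it with that tree. A cheapest routing tree $T^*$ has optimal social cost. For $\alpha\ge1$, we call a routing tree $T$ \emph{$\alpha$-stable} if it is an exact equilibrium once the costs of the edges outside $T$ are multiplied by $\alpha$. An $\alpha$-stable tree is an $\alpha$-approximate equilibrium of the original game.

Fix a reference orientation of the edges. For an oriented path or cycle $R$, let $\chi_R\in\{0,\pm1\}^E$ be its signed incidence vector. A \emph{flow} is a vector $x\in\mathbb R^E$ whose net outflow at each $v\ne r$ is the number of agents at $v$. Its entries may have either sign. A routing tree $T$ gives the flow $x_T=\sum_i\chi_{P_i}$.

A \emph{load function} is a concave nondecreasing function $f$ on $[0,\infty)$ with $f(0)=0$. Every load function is subadditive. It defines the potential
\[
\Phi_f(x)=\sum_{e\in E}c(e)f(|x_e|),
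\]
and we write $\Phi_f(T)$ for $\Phi_f(x_T)$.

\begin{lemma}\label{lem:tree}
For every load function $f$ and every flow $x$, there is a routing tree $T$ with $\Phi_f(T)\le\Phi_f(x)$.
\end{lemma}

\begin{proof}
First cancel all directed cycles of $x$, which increases no $|x_e|$. If the support still contains a cycle $C$, then $C$ has edges carrying flow in both directions. The values of $t$ for which no entry of $x+t\chi_C$ reverses its sign therefore form a compact interval around $0$. The potential is concave on this interval, so at one of the endpoints it is at most $\Phi_f(x)$. Moving to that endpoint shrinks the support and creates no directed cycle. Eventually the support is a forest. Since $r$ is the only sink, the flow is then that of a routing tree.
\end{proof}

We call this procedure \textsc{MakeTree}. It takes at most $|E|$ steps and preserves integrality. Once the directed cycles are gone, all entries have absolute value at most $n$.

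Let $T$ be a routing tree and $C$ an oriented cycle. The \emph{signed load} $y_e$ of $e\in C$ is $n_e$ if $e\in T$ and $C$ traverses $e$ toward the root, $-n_e$ if $e\in T$ and $C$ traverses it away from the root, and $0$ if $e\notin T$. Let $b_y$ be the total cost of the edges of $C$ with signed load $y$. Pushing $t$ units around $C$ changes the potential by
\[
\Psi_C(t)=\Phi_f(x_T+t\chi_C)-\Phi_f(T)=\sum_y b_y\bigl(f(|y+t|)-f(|y|)\bigr).
\]
For a nonnegative measure $\nu$ on $\mathbb R$, define
\begin{equation}\label{eq:avg}
L_\nu f(y)=\int\bigl(f(|y+t|)-f(|y|)\bigr)\,d\nu(t),
\qquad\text{so that}\qquad
\int\Psi_C\,d\nu=\sum_y b_y\,L_\nu f(y).
\end{equation}
All such integrals in this paper converge absolutely. If $\nu$ is supported on the integers, we write $\nu_k$ for its mass at $k$.

An \emph{ear} of $T$ is a path between two distinct vertices of $T$ that has no edge and no inner vertex in $T$. An ear from $u$ to $v$, followed by the tree path from $v$ to $u$, is an \emph{ear cycle}. Every ear cycle has $b_0\ge1$. The next lemma reduces all deviations to ear cycles.

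\begin{lemma}\label{lem:ears}
Let $\alpha\ge1$ and $0\le\beta\le1/2$. Suppose that every ear cycle of $T$ satisfies
\begin{equation}\label{eq:ear}
\sum_{m\ge1}\frac{b_{-m}}m\le\alpha b_0+\beta b_{-1}+\sum_{m\ge1}\frac{b_m}{m+1}.
\end{equation}
Then an agent who moves from her path $P$ to a path $Q$ saves at most
\[
(\alpha-1)\,c(Q\setminus T)+\beta\, c(\{e\in P:n_e=1\}).
\]
In particular, if $\beta=0$ then $T$ is $\alpha$-stable.
\end{lemma}

\begin{proof}
Put $h(0)=\alpha$ and $h(-1)=-1+\beta$. Put $h(m)=1/(m+1)$ for $m\ge1$ and $h(-m)=-1/m$ for $m\ge2$. Then \eqref{eq:ear} says that $\sum_{e\in C}c(e)h(y_e)\ge0$. For $m\ge1$ we have $h(-m)\le0\le h(m)$ and $h(m)+h(-m)\le0$.

The path $Q$ splits into edges of $T$ and ears. The corresponding ear cycles sum to $\chi_Q-\chi_P$, because the difference is a circulation supported on a tree. Add up their inequalities. Each edge of $Q\setminus T$ occurs once. For an edge $e\in T$, two traversals in opposite directions contribute at most $0$. The net number of traversals toward the root is $-1$ if $e\in P\setminus Q$, is $\pm1$ if $e\in Q\setminus P$, and is $0$ or $-2$ otherwise. Hence
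\[
0\le\sum_{e\in P\setminus Q}c(e)h(-n_e)+\sum_{e\in Q\setminus P}c(e)h(n_e).
\]
The agent's saving is $\sum_{e\in P\setminus Q}c(e)/n_e-\sum_{e\in Q\setminus P}c(e)/(n_e+1)$, and the claim follows.
\end{proof}

\section{Algorithm}\label{sec:alg}

The algorithm is a local search that starts from a routing tree $T_0$. For Theorem~\ref{thm:main} we take $T_0=T^*$. We first define the potential, and then the moves.

Let $\theta=\eps/300$, and for integers $m\ge0$ define
\[
\pi_m=\prod_{j=1}^m\frac{j}{j+\theta},
\qquad
D(m)=\sum_{j=1}^m\frac{\pi_j}{j}=\frac{1-\pi_m}{\theta}.
\]
The last equality holds because $\pi_{j-1}-\pi_j=\theta\pi_j/j$. Thus $D(m)$ is a damped harmonic number, with $D(m)\le H_m$ and $D(m)<1/\theta$. We extend $D$ linearly between integers. In Sections~\ref{sec:alg} and~\ref{sec:analysis}, the load function is
\[
f(x)=D(x)-50\theta\min\{x,1\}.
\]
Its successive slopes are $f(1),\pi_2/2,\pi_3/3,\dots$, and
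\begin{equation}\label{eq:f1}
f(1)=\pi_1-50\theta\ge1-51\theta\ge0.83.
\end{equation}
The slopes are positive and decreasing, so $f$ is indeed a load function.

Let $T$ be the current tree, with paths $P_i$. Each move proposes a flow.

\textbf{Cycle moves.} Choose two vertices of $T$ that are joined by an ear, and let $C$ be the ear cycle of a cheapest such ear. Choose an integer $t$ with $|t|\le n$. The proposed flow is $x_T+t\chi_C$. These moves are responsible for stability.

\textbf{Group moves.} Let $P_i^0$ be the path of agent $i$ in $T_0$. Number the agents in a depth first order of $T_0$, so that the users of any edge of $T_0$ are consecutive. Choose a \emph{size} $K\in\{12,24,\dots,12n\}$ and a residue modulo $K$. Put $z_i=K$ if $i$ has this residue, and $z_i=0$ otherwise. The proposed flow is
\begin{equation}\label{eq:groupflow}
\sum_i z_i\chi_{P_i}+\sum_i(1-z_i)\chi_{P_i^0}.
\end{equation}
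In words, traffic is gathered along $T_0$ at every $K$-th agent and then follows her current path. These moves give the logarithmic dependence of the cost on $\eps$.

\begin{algorithm}[ht]
\caption{Local search for the damped potential.}\label{alg}
\begin{algorithmic}[1]
\State $T\gets T_0$
\While{some cycle move or group move proposes a flow $x$ with $\Phi_f(x)<\Phi_f(T)-\theta$}
\State $T\gets\textsc{MakeTree}(x)$
\EndWhile
\State \Return $T$
\end{algorithmic}
\end{algorithm}

\section{Analysis}\label{sec:analysis}

We first bound the number of iterations. We then prove that the output tree $T$ is stable, and finally bound its cost.

\subsection{Termination}

\begin{lemma}\label{lem:term}
Algorithm~\ref{alg} stops after at most $c(T_0)/\theta^2$ iterations. At that point, $\Psi_C(t)\ge-\theta$ for every ear cycle $C$ of $T$ and every integer $t$.
\end{lemma}

\begin{proof}
The potential is nonnegative and starts below $c(T_0)/\theta$. By Lemma~\ref{lem:tree}, it falls by more than $\theta$ in each iteration. The stopping rule gives the second claim for cheapest ears and $|t|\le n$. A more expensive ear between the same vertices can only increase $\Psi_C(t)$. Since all loads are at most $n$, we also have $\Psi_C(t)\ge\Psi_C(n)$ and $\Psi_C(-t)\ge\Psi_C(-n)$ for $t\ge n$.
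\end{proof}

\subsection{Stability}

In view of \eqref{eq:avg} and Lemma~\ref{lem:ears}, we want a measure $\nu$ with $L_\nu f(m)\le1/(m+1)$ and $L_\nu f(-m)\le-1/m$. We build it from two parts, and measure errors in units of
\[
\rho_m=\pi_m\,m^{-3/2}\qquad(m\ge1).
\]
At integers $m\ge0$ we have $D(m)=1/\theta-g(m)$, where $g$ is given by the Beta integral
\begin{equation}\label{eq:beta}
g(m)=\frac{\pi_m}{\theta}=\int_0^1u^m(1-u)^{\theta-1}\,du .
\end{equation}

Let $a_k$ be the coefficient of $u^k$ in $(1-u)^{1-\theta}$, with $a_{-1}=0$. Let $s_k=a_0+\dots+a_k$, which is the coefficient of $u^k$ in $(1-u)^{-\theta}$. Then $a_0=s_0=1$ and
\begin{equation}\label{eq:rec}
(k+1)a_{k+1}=(k-1+\theta)a_k\quad(k\ge-1),
\qquad
s_k=\prod_{j=1}^k\Bigl(1-\frac{1-\theta}{j}\Bigr)=\frac{\theta}{k\,\pi_{k-1}}\quad(k\ge1).
\end{equation}
For $k\ge1$, put $\mu_k=-a_k=(1-\theta)s_{k-1}/k>0$. Since $s_k\to0$, $\mu$ is a probability distribution on the positive integers. The following lemma shows that averaging with $\mu$ undoes the damping.

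\begin{lemma}\label{lem:mu}
We have
\[
L_\mu D(m)=\frac1{m+1}\quad(m\ge0),
\qquad
L_\mu D(-m)\le-\frac1m+3\theta\rho_m\quad(m\ge1).
\]
Moreover, $\mu_m\le\frac32\theta\rho_m$ for $m\ge2$.
\end{lemma}

\begin{proof}
For every integer $y$, we have $L_\mu D(y)=\sum_{k\ge0}a_k\,g(|y+k|)$. For $y=m\ge0$, \eqref{eq:beta} gives
\[
L_\mu D(m)=\int_0^1u^m(1-u)^{1-\theta}(1-u)^{\theta-1}\,du=\frac1{m+1}.
\]
In particular $\sum_k\mu_kD(k)=1$, and therefore
\[
L_\mu D(-1)=-D(1)+\sum_{k\ge2}\mu_kD(k-1)\le-D(1)+1-\mu_1D(1)=-1+3\theta\rho_1 .
\]

For the other negative arguments, we split the sum at $k=m$:
\[
L_\mu D(-m)=A_m+B_m+\frac{\mu_m}{\theta},
\qquad\text{where}\quad
A_m=\sum_{j=0}^ma_{m-j}\,g(j),\quad B_m=\sum_{j\ge0}a_{m+j}\,g(j).
\]
Both sums can be evaluated. Put $\gamma_j=(j+\theta)g(j)$, so that $\gamma_0=1$ and $\gamma_{j+1}=(j+1)g(j)$. By \eqref{eq:rec},
\begin{align*}
(m+\theta)a_{m-j}-(m-1+\theta)a_{m-j-1}&=(j+\theta)a_{m-j}-(j+1)a_{m-j-1} &&(0\le j\le m),\\
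m\,a_{m+j+1}-(m-1)a_{m+j}&=(j+\theta)a_{m+j}-(j+1)a_{m+j+1} &&(j\ge0).
\end{align*}
Multiply by $g(j)$ and sum over $j$. For $m\ge1$, the right sides telescope:
\begin{align*}
(m+\theta)A_m-(m-1+\theta)A_{m-1}&=\sum_{j=0}^m(\gamma_ja_{m-j}-\gamma_{j+1}a_{m-j-1})=a_m,\\
mB_{m+1}-(m-1)B_m&=\sum_{j\ge0}(\gamma_ja_{m+j}-\gamma_{j+1}a_{m+j+1})=a_m .
\end{align*}
In the second line we used $|\gamma_ja_{m+j}|\le s_{m+j-1}/\theta\to0$. Since $\theta A_0=1$, summing over $m$ gives
\[
(m+\theta)A_m=s_m,\qquad (m-1)B_m=s_{m-1}-1.
\]
Now let $m\ge2$. Using \eqref{eq:rec} and $1-\pi_{m-2}=\theta D(m-2)$, we obtain
\begin{align*}
L_\mu D(-m)+\frac1m
&=\frac{s_m}{m+\theta}+\frac{s_{m-1}}{m-1}+\frac{\mu_m}{\theta}-\frac1{m(m-1)}\\
&=\frac{\theta}{m(m-1)\pi_{m-2}}\Bigl(D(m-2)+1+\frac1{m-1}-\frac1{m+\theta}\Bigr)\\
&\le\frac{\theta\,(1+H_{m-1})}{m(m-1)\pi_{m-2}}=\theta R_m\rho_m,
\qquad\text{where}\quad R_m=\frac{(1+H_{m-1})\sqrt m}{(m-1)\,\pi_m\pi_{m-2}}.
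\end{align*}
Also $\mu_m\le\theta/(m(m-1)\pi_{m-2})\le\frac12\theta R_m\rho_m$. It remains to show that $R_m\le3$.

We have $R_2=2\sqrt2/\pi_2<3$ and
\[
\frac{R_{m+1}}{R_m}=\Bigl(1+\frac1{m(1+H_{m-1})}\Bigr)\Bigl(1+\frac1m\Bigr)^{1/2}\Bigl(1-\frac1m\Bigr)\Bigl(1+\frac\theta{m+1}\Bigr)\Bigl(1+\frac\theta{m-1}\Bigr).
\]
For $m=2$ this ratio is below $0.8$. For $m\ge3$ its logarithm is at most $(\frac25+\frac12-1+3\theta)/m<0$. So $R_m$ is decreasing.
\end{proof}

To cancel the error $3\theta\rho_m$, we push flow around the cycle in both directions. Define a symmetric measure $\sigma$ on the nonzero integers by $\sigma_{\pm1}=4$ and $\sigma_{\pm k}=k^{-5/2}$ for $k\ge2$.

\begin{lemma}\label{lem:sigma}
We have $L_\sigma D(0)\le10$, and $L_\sigma D(\pm m)\le-\rho_m$ for $m\ge1$.
\end{lemma}

\begin{proof}
For $m\ge1$, write $L_\sigma D(\pm m)=\sum_{k\ge1}\sigma_k\Delta_k$, where $\Delta_k=D(m+k)+D(|m-k|)-2D(m)$.

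Let $k\le m$. By \eqref{eq:beta} and the inequality $\sinh(kx)\ge k\sinh x$ for $x\ge0$,
\[
-\Delta_k=\int_0^1u^m\bigl(u^{-k/2}-u^{k/2}\bigr)^2(1-u)^{\theta-1}du\ \ge\ -k^2\Delta_1
=k^2\Bigl(\frac{\pi_m}m-\frac{\pi_{m+1}}{m+1}\Bigr)\ge\frac{k^2\pi_m}{m(m+1)}.
\]
Next,
\[
\sum_{k=1}^mk^2\sigma_k=3+\sum_{k=1}^mk^{-1/2}\ge2\sqrt m+\frac2{\sqrt m}.
\]
Indeed, equality holds at $m=1$, and from $m$ to $m+1$ the right side grows by at most $2/\sqrt{m+1}-1/\sqrt m\le1/\sqrt{m+1}$. Hence the terms with $k\le m$ contribute at most $-2\rho_m$.

For $k>m$, concavity gives $\Delta_k\le2(D(k)-D(m))\le2\pi_m(H_k-H_m)$. A convex function is at most its average over a unit interval centered at the argument. Applying this twice to $x^{-5/2}$, we get
\begin{equation}\label{eq:tail}
\sum_{k>m}k^{-5/2}(H_k-H_m)=\sum_{j>m}\frac1j\sum_{k\ge j}k^{-5/2}\le\frac23\sum_{j>m}\Bigl(j-\frac12\Bigr)^{-5/2}\le\frac49\,m^{-3/2}.
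\end{equation}
So the terms with $k>m$ contribute at most $\frac89\rho_m$, which proves the second claim.

Finally, $\sum_{k\ge1}k^{-5/2}<\frac32$. Together with \eqref{eq:tail} for $m=1$, this gives
\[
L_\sigma D(0)\le2\sum_{k\ge1}\sigma_kH_k\le2\Bigl(3+\frac32+\frac49\Bigr)<10.\qedhere
\]
\end{proof}

Let $\nu=\mu+4\theta\sigma$. Its total mass $\|\nu\|$ lies between $1$ and $2$. By Lemmas~\ref{lem:mu} and~\ref{lem:sigma}, for $m\ge1$,
\begin{equation}\label{eq:nuD}
L_\nu D(0)\le1+40\theta,\qquad
L_\nu D(m)\le\frac1{m+1}-4\theta\rho_m,\qquad
L_\nu D(-m)\le-\frac1m-\theta\rho_m .
\end{equation}
The only remaining error is at signed load $0$. The term $-50\theta\min\{x,1\}$ in $f$ moves it to signed load $-1$.

\begin{lemma}\label{lem:nu}
We have $L_\nu f(0)\le1-10\theta$ and $L_\nu f(-1)\le-1+53\theta$. Furthermore, $L_\nu f(m)\le1/(m+1)$ for $m\ge1$, and $L_\nu f(-m)\le-1/m$ for $m\ge2$.
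\end{lemma}

\begin{proof}
By the definition of $f$,
\[
L_\nu f(0)=L_\nu D(0)-50\theta\|\nu\|,\qquad
L_\nu f(y)=L_\nu D(y)+50\theta\,\nu_{-y}\quad\text{for integers }y\ne0.
\]
The first two claims follow from \eqref{eq:nuD}, since $\|\nu\|\ge1$ and $\nu_1=1+15\theta\le1.05$.

The sequence $m\pi_m$ is increasing, so $m^{-5/2}\le\rho_m/\pi_1\le1.01\rho_m$. Hence $\nu_{-m}\le17\theta\rho_m$ for $m\ge1$. Using the last claim of Lemma~\ref{lem:mu}, we also get $\nu_m\le(1.5+4.04)\theta\rho_m\le6\theta\rho_m$ for $m\ge2$. Since $50\theta\le1/6$, the slack in \eqref{eq:nuD} absorbs the added term in both cases.
\end{proof}

\begin{lemma}\label{lem:stable}
The output $T$ has properties (a) and (b) of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Let $C$ be an ear cycle. Lemma~\ref{lem:term} and \eqref{eq:avg} give $\sum_yb_yL_\nu f(y)\ge-2\theta\ge-2\theta b_0$. By Lemma~\ref{lem:nu},
\begin{equation}\label{eq:final}
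\sum_{m\ge1}\frac{b_{-m}}m\le b_0+53\theta\, b_{-1}+\sum_{m\ge1}\frac{b_m}{m+1}.
\end{equation}
Apply Lemma~\ref{lem:ears} with $\alpha=1$ and $\beta=53\theta\le\eps/2$. An agent saves at most $\eps/2$ times the cost of the edges that she uses alone. This is at most an $\eps/2$ fraction of her payment, and $(1-\eps/2)(1+\eps)\ge1$. This proves (a).

For (b), consider the inequality $\Psi_C(1)+\Psi_C(-1)\ge-2\theta b_0$. On the left side, the coefficient of $b_0$ is $2f(1)$, and that of $b_{-1}$ is $f(2)-2f(1)\le\frac12-f(1)$. All other coefficients are nonpositive by concavity. With \eqref{eq:f1}, this yields
\[
b_{-1}\le\frac{2f(1)+2\theta}{f(1)-1/2}\,b_0\le5.1\,b_0 .
\]
Hence $53\theta b_{-1}\le\eps b_0$. So \eqref{eq:final} implies \eqref{eq:ear} with $\alpha=1+\eps$ and $\beta=0$, and $T$ is $(1+\eps)$-stable.
\end{proof}

\subsection{Cost Analysis}

The potential never increases, so $f(1)\,c(T)\le\Phi_f(T_0)\le c(T_0)/\theta$. This already gives $c(T)=O(1/\eps)\,c(T_0)$. We sharpen the bound with the group moves, following~\cite{Mam}.

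\begin{lemma}\label{lem:group}
For every group size $K$, the output $T$ satisfies
\[
\sum_{e\in T}c(e)\max\Bigl\{0,\ \frac{f(n_e)}{f(K)}-\frac{n_e}K\Bigr\}\le c(T_0)+\frac{\theta}{f(K)}.
\]
\end{lemma}

\begin{proof}
Choose the residue uniformly at random, and let $x$ be the flow \eqref{eq:groupflow}. The first sum in \eqref{eq:groupflow} puts the load $Z_e=\sum_{i:e\in P_i}z_i$ on $e$. This is a nonnegative multiple of $K$ with mean $n_e$. By Jensen's inequality and by subadditivity,
\[
\mathbb E f(Z_e)\le\min\{f(n_e),\ n_ef(K)/K\}.
\]
The second sum in \eqref{eq:groupflow} is supported on $T_0$. It has absolute value at most $K$ on each edge, because the users of that edge in $T_0$ are consecutive. The stopping rule and subadditivity now give
\[
\Phi_f(T)-\theta\le\mathbb E\,\Phi_f(x)\le\sum_{e\in T}c(e)\min\{f(n_e),\ n_ef(K)/K\}+f(K)\,c(T_0).
\]
Rearrange and divide by $f(K)$.
\end{proof}

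\begin{lemma}\label{lem:cost}
The output satisfies $c(T)\le(42+7\ln(1/\eps))\,c(T_0)$.
\end{lemma}

\begin{proof}
Let $S(k)=\sum_{e:\,n_e\le k}c(e)f(n_e)$. Fix $1\le k\le n$ and take $K=12k$. By \eqref{eq:f1}, we have $f(K)\le f(k)+\ln12\le4f(k)$. For $m\le k$, concavity gives $m/k\le f(m)/f(k)$, and so
\[
\frac{f(m)}{f(K)}-\frac mK\ge\Bigl(\frac14-\frac1{12}\Bigr)\frac{f(m)}{f(k)}=\frac{f(m)}{6f(k)}.
\]
Since $\theta/f(K)\le0.005\,c(T_0)$, Lemma~\ref{lem:group} implies $S(k)\le6.03\,f(k)\,c(T_0)$. Summing by parts,
\begin{align*}
c(T)=\sum_{k=1}^n\frac{S(k)-S(k-1)}{f(k)}
&=\frac{S(n)}{f(n)}+\sum_{k=1}^{n-1}\frac{S(k)}{f(k)}\Bigl(1-\frac{f(k)}{f(k+1)}\Bigr)\\
&\le6.03\Bigl(1+\ln\frac{f(n)}{f(1)}\Bigr)c(T_0).
\end{align*}
Finally, $f(n)/f(1)\le362/\eps$ and $6.03\,(1+\ln362)<42$.
\end{proof}

Lemmas~\ref{lem:stable} and~\ref{lem:cost} with $T_0=T^*$ prove Theorem~\ref{thm:main}. If every terminal hosts at least two agents, then no edge of a routing tree has load one, and Theorem~\ref{thm:exact} follows.

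\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $T_0$ be the standard $2$-approximate Steiner tree. Each iteration examines polynomially many moves, and cheapest ears are found by shortest path computations. Only the values of $f$ at integers $O(n)$ are needed, and these are rationals of polynomial size. The first claim follows from Lemmas~\ref{lem:term}, \ref{lem:stable} and~\ref{lem:cost}.

For the second claim, contract every edge of cost less than $\eps\, c(T_0)/|E|$, and discard the agents whose terminals merge with the root. The optimum is now at most $|E|/\eps$ times the smallest edge cost. So we can find in polynomial time a $(1+\eps)$-stable tree $T'$ of the contracted graph, of cost $O(\log(2/\eps))\,c(T^*)$. Add a spanning forest of the contracted edges and delete unused edges, to obtain a routing tree of $G$. Subsidize its contracted edges fully, and subsidize a fraction $\eps/(1+\eps)$ of each edge of $T'$.

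On the edges that were not contracted, the resulting costs are those of property (b) divided by $1+\eps$. Any deviation in $G$ contains the edges of a deviation in the contracted graph, so it is not profitable. The subsidies total at most $\eps\, c(T_0)+\eps\, c(T')=O(\eps\log(2/\eps))\,c(T^*)$. Running this procedure with a small constant multiple of $\eps^2$ in place of $\eps$ completes the proof.
\end{proof}

\section{Extensions}

Each of the two remaining theorems uses its own load function. In both cases, $T$ minimizes the potential over all routing trees. By Lemma~\ref{lem:tree}, it then minimizes the potential over all flows, so $\Psi_C(t)\ge0$ for every oriented cycle $C$ and every real $t$.

\subsection{Weighted Agents}

Now agent $i$ has a weight $w_i>0$. The load $n_e$ is the total weight of the users of $e$, and agent $i$ pays $c(e)w_i/n_e$ for each edge $e$ of her path. The net outflow of a flow at a terminal is the total weight located there. Lemma~\ref{lem:tree} and \eqref{eq:avg} hold as before. We take $f(x)=\sqrt x$.

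Let $\nu$ consist of a unit mass at $t=1$, together with the density $\frac32(k+4)^{-5/2}$ at $t=-k$ for real $k>0$.

\begin{lemma}\label{lem:sqrt}
The function $h=L_\nu f$ satisfies $h(-m)\le-\frac1{2m}$ for all real $m\ge1$, and $h(y)\le\frac{5}{4(|y|+1)}$ for all real $y$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
h(y)=\sqrt{|y+1|}-\sqrt{|y|}+\int_0^\infty\frac{\operatorname{sign}(k-y)}{2\,|k-y|^{1/2}(k+4)^{3/2}}\,dk .
\]
For $y\ne-4$, the integrand has the antiderivative $\frac1{y+4}\sqrt{|k-y|/(k+4)}$. Using continuity at $y=-4$, we get for all $m\ge0$ that
\[
h(-m)=\sqrt{|m-1|}-\sqrt m+\frac1{2(2+\sqrt m)},
\qquad
h(m)=\sqrt{m+1}-\sqrt m+\frac{2-\sqrt m}{2(m+4)}.
\]

\textbf{Case 1: $y=-m$ with $m\ge1$.} Put $q=\sqrt m-\sqrt{m-1}\in(0,1]$, so that $\sqrt m=(1+q^2)/(2q)$. Then
\[
-m\,h(-m)=\frac{1+q^2}{1+4q+q^2}+\frac{q(1+q^2)}4 .
\]
This is at least $\frac12$ if and only if $(1-2q)(2-3q)+2q^3+4q^4+q^5\ge0$. The product $(1-2q)(2-3q)$ is nonnegative for $q\le\frac12$. For $q>\frac12$ it is at least $-\frac1{24}$, while $2q^3>\frac14$. This proves the first claim, and also the second claim for $y\le-1$.

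\textbf{Case 2: $y=-m$ with $0<m<1$.} Here $h(-m)\le\frac54-\sqrt m\le\frac5{4(m+1)}$, since $\frac54\sqrt m\le m+1$.

\textbf{Case 3: $y=m\ge0$.} Put $p=\sqrt m$ and $q=\sqrt{m+1}-\sqrt m\in(0,1]$, so that $2pq=1-q^2$. Then
\[
(m+1)h(m)=1+\frac{q(3+q^2)}4+\frac{3(p-2)}{2(p^2+4)}.
\]
Suppose that $p\le1$. The second term is at most $q\le1/(1+p)\le1-p/2$. The third term is at most $p/2-3/4$, since this inequality reduces to $p(p^2-\frac32p+1)\ge0$. So the total is at most $5/4$.

Suppose that $p\ge1$. The second term equals $(1-q^2)(3+q^2)/(8p)$, which is at most $3/(8p)$. Moreover,
\[
\frac14-\frac3{8p}-\frac{3(p-2)}{2(p^2+4)}=\frac{(2p-1)(p-\frac72)^2+\frac p2+\frac14}{8p(p^2+4)}>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $T$ minimize $\sum_ec(e)\sqrt{n_e}$. Consider an agent with path $P$ and an alternative path $Q$. Scaling all weights changes neither the payments nor the set of minimizers, so we may assume that her weight is $1$. Then $n_e\ge1$ for all $e\in P$.

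Cut $Q$ at every vertex that it shares with $P$. Each piece is either an edge of $P$, or a \emph{detour} with no edge and no inner vertex in $P$. A detour $R$ forms a cycle with the segment $P_R$ of $P$ between its ends. Orient this cycle so that it traverses $P_R$ away from the root. By \eqref{eq:avg} and Lemma~\ref{lem:sqrt},
\[
\frac12\sum_{e\in P_R}\frac{c(e)}{n_e}\le\frac54\sum_{e\in R}\frac{c(e)}{n_e+1}.
\]
The detours partition $Q\setminus P$. Every $e\in P\setminus Q$ lies in some $P_R$, because some piece of $Q$ has its ends on opposite sides of $e$ along $P$. Summing over the detours shows that the agent's payment on $P\setminus Q$ is at most $5/2$ times what she would pay on $Q\setminus P$. Her payment on $P\cap Q$ does not change. So $T$ is a $5/2$-approximate equilibrium.

For the cost bound, scale so that the smallest weight is $1$, and let $T_0=T^*$. Represent the agents, in depth first order, by consecutive half-open intervals of lengths $w_i$. For a real $K>0$, choose $u\in[0,K)$ uniformly, and let $z_i$ be $K$ times the number of points of $u+K\mathbb Z$ in the interval of agent $i$. Then $\mathbb Ez_i=w_i$, and the sum of $w_i-z_i$ over consecutive agents has absolute value at most $K$. The proof of Lemma~\ref{lem:group} therefore applies to the flow $\sum_iz_i\chi_{P_i}+\sum_i(w_i-z_i)\chi_{P_i^0}$, with $0$ in place of $\theta$. It gives
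\[
\sum_{e\in T}c(e)\max\bigl\{0,\ \sqrt{n_e/K}-n_e/K\bigr\}\le c(T^*).
\]
For $K=16\cdot9^j$, every edge with $9^j\le n_e<9^{j+1}$ has coefficient at least $3/16$. All loads in $T$ lie in $[1,W]$, so $c(T)\le\frac{16}3(1+\log_9W)\,c(T^*)$.
\end{proof}

\subsection{Nearly Optimal Trees}

\begin{proof}[Proof of Theorem~\ref{thm:nearopt}]
The agents are again unweighted. Take $D$ and $\nu$ from Sections~\ref{sec:alg} and~\ref{sec:analysis}, with $\theta=1/300$. Let $K=\lceil75/\delta\rceil$, and let $T$ minimize the potential of the load function
\[
f(x)=\min\{x,1\}+\frac1{4K}D(x/K).
\]
Since $1\le f(x)\le1+\delta$ for $x\ge1$, we have $c(T)\le(1+\delta)c(T^*)$. Fix an ear cycle $C$. We treat small and large loads separately.

For an integer $1\le k<K$, consider the inequality $\Psi_C(k)+\Psi_C(-k)\ge0$. The first term of $f$ contributes $2b_0-b_k-b_{-k}$. The second term contributes at most $0$ at signed loads $|y|\ge k$, by concavity. It contributes at most $b_y/(2K)$ at each signed load $|y|<k$, because $D$ is $1$-Lipschitz. Hence
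\[
b_k+b_{-k}\le2b_0+\frac1{2K}\sum_{|y|<k}b_y .
\]
By induction, $b_k+b_{-k}\le4b_0$ for all $1\le k<K$. Consequently,
\begin{equation}\label{eq:low}
\sum_{1\le m<K}\frac{b_{-m}}m\le4H_K\,b_0,
\qquad
\sum_{|y|<K}b_y\le4K\,b_0 .
\end{equation}

Next, sum the inequalities $\Psi_C(Kt)\ge0$ over the integers $t$, with weights $4\nu_t$. Write $h=L_\nu D$. Since $\|\nu\|\le2$, we get
\[
0\le8b_0+\frac1K\sum_yb_y\,h(y/K).
\]
The function $h$ is linear between consecutive integers, so \eqref{eq:nuD} gives $h\le2$ everywhere. For integers $m\ge K$, it also gives
\[
h(m/K)\le\frac1{\lfloor m/K\rfloor+1}\le\frac K{m+1},
\qquad
h(-m/K)\le-\frac Km,
\]
where the last inequality uses the convexity of $1/x$. By the second part of \eqref{eq:low},
\[
\sum_{m\ge K}\frac{b_{-m}}m\le16\,b_0+\sum_{m\ge K}\frac{b_m}{m+1}.
\]
Adding the first part of \eqref{eq:low} and applying Lemma~\ref{lem:ears}, we conclude that $T$ is $(16+4H_K)$-stable. This proves the upper bound.

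For the lower bound we use the familiar example of a path with a bypass edge (see, e.g.,~\cite{ACFK}). Take a path of $n$ unit edges starting at $r$, with one agent at each vertex other than $r$. Join its far end to $r$ by an edge of cost $2$. The optimum is $n$, and every state that uses the extra edge costs at least $n+1$. If $n<1/\delta$, the path is therefore the only state of cost at most $(1+\delta)n$. In this state the farthest agent pays $H_n$, and she could pay $2$ instead. Taking $n=\lceil1/\delta\rceil-1$ for $\delta<1$ shows that the approximation factor must be at least $H_n/2\ge\frac12\ln(1/\delta)$.
\end{proof}

\end{document}
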